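# The Katok–Katok conjecture for Weyl chamber flows on congruence quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the smooth cohomology of an exponentially mixing algebraic abelian action of rank $k$ trivializes in every degree below $k$, and we construct a tame homotopy operator. For Weyl chamber flows on compact irreducible congruence quotients we also prove a Livšic theorem in degree $k$: a smooth function whose integrals over all compact orbits vanish is a coboundary. This proves the smooth Katok–Katok conjecture for these flows.

## 1. Introduction

Let $G$ be a connected semisimple Lie group with trivial centre, no compact factors and real rank $k\ge2$. Let $A\cong\mathbb R^k$ be a split Cartan subgroup, with centralizer $MA$ and $M$ compact. Let $\Gamma$ be a torsion-free irreducible cocompact lattice. The right action of $A$ on $X=\Gamma\backslash G/M$ is the *Weyl chamber flow*. Its smooth cohomology is that of the orbitwise de Rham complex $\Lambda^\bullet\mathfrak a^*\otimes C^\infty(X)$.

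A. Katok and S. Katok [KK1] made the following conjecture for the standard higher rank actions, which include these flows.

- **(I)** In degrees $1\le n<k$, every smooth cocycle is smoothly cohomologous to a constant one.
- **(II)** In degree $k$, the only obstructions to being a coboundary are the integrals over compact orbits.

### Previous results

For $k=1$, (II) is Livšic's theorem. Its proof uses the closing lemma, which in higher rank controls only one direction of the resulting torus.

Katok and Spatzier [KS] proved (I) for $n=1$. Wang [W1] extended this to general partially hyperbolic algebraic actions, with tame estimates. She later proved local rigidity [W2], using approximate solutions in place of tame inverses of the coboundary operators.

Katok and Katok proved the conjecture for toral automorphisms [KK1, KK2]. Ramírez [R1, R2] proved (I) for products of groups $SO^\circ(n_i,1)$. He also showed that, for those groups, the invariant distributions are the only obstructions in degree $k$.

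To my knowledge, (I) was open in degrees $n\ge2$ whenever $G$ has a simple factor of higher rank, and (II) was open for every irreducible Weyl chamber flow of rank at least two.

### New results

By Margulis' arithmeticity theorem, $\Gamma$ arises from a simply connected, absolutely almost simple, anisotropic group $\mathbf G$ over a number field $F$, through a surjection $\mathbf G(F\otimes\mathbb R)\to G$ with compact kernel. We call $\Gamma$ a *congruence lattice* if it contains the image of a congruence subgroup of $\mathbf G(F)$. Every $\Gamma$ is commensurable with such a lattice.

**Theorem 1.**

(a) *Statement (I) holds for every $\Gamma$.*

(b) *Let $\Gamma$ be a congruence lattice, and let $X_1,\dots,X_k$ be a basis of $\mathfrak a$. For $f\in C^\infty(X)$ the following are equivalent.*

1. *The integral of $f$ over every compact $A$-orbit is zero.*
2. *$\int_Xf=0$ and $\int_A\langle f\circ a,f\rangle\,da=0$.*
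3. *$f=X_1g_1+\dots+X_kg_k$ with $g_i\in C^\infty(X)$.*

*Consequently the measures on compact orbits span a weak-$*$ dense subspace of the invariant distributions.*

Part (a) is a case of a general theorem. Let $A\cong\mathbb Z^j\times\mathbb R^{k-j}$ be a closed cocompact subgroup of $\mathbb R^k$, with a continuous homomorphism to a Lie group $H$. Let $(\pi,\mathcal H)$ be a unitary representation of $H$, with Sobolev spaces $\mathcal H^s$. Assume that for some $s_0\in\mathbb N$ and $\gamma>0$,
$$|\langle\pi(a)v,w\rangle|\le Ce^{-\gamma|a|}\|v\|_{s_0}\|w\|_{s_0}\qquad(a\in A).\tag{M}$$

Let $\Omega^n$ be the space of smooth $\mathcal H^\infty$-valued $n$-forms on $\mathbb R^k$ with $\omega(x+a)=\pi(a)\omega(x)$ for $a\in A$. For $A=\mathbb R^k$ this is the usual orbitwise complex. In general it is the complex of the suspension, and it computes $H^n(A,\mathcal H^\infty)$. Put
$$\|\omega\|_s=\sup_x\sum_{|\beta|+j\le s}\|\partial^\beta\omega(x)\|_j,$$
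where $x$ ranges over a fixed compact set mapping onto $\mathbb R^k/A$. Set $\Pi\omega=\int_{\mathbb R^k}\omega\in\mathcal H^{-s_0}$ in degree $k$, and $\Pi=0$ in lower degrees.

**Theorem 2.** *Assume (M), and put $s_*=2s_0+\dim H+2$. There are linear maps $\mathsf K:\Omega^n\to\Omega^{n-1}$ and $R$ such that*
$$d\mathsf K+\mathsf Kd=1-R\Pi,\qquad \|\mathsf K\omega\|_s\le C_s\|\omega\|_{s+s_*}\quad(s\in\mathbb N).$$
*Hence $H^n(A,\mathcal H^\infty)=0$ for $n<k$, and a $k$-form $\omega$ is exact if and only if $\Pi\omega=0$.*

No accessibility or semisimplicity is assumed. On mean-zero functions, (M) holds for:

- closed subgroups of a split Cartan subgroup acting on the symmetric and twisted spaces of [W1], by [W1, §6.4];
- $\mathbb Z^k$-actions by nilmanifold automorphisms whose nontrivial elements are all ergodic [GS].

So (I) holds for all these actions. Statement (II) is proved here only for Weyl chamber flows and congruence lattices. The Hölder category is not treated.

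### Method

Theorem 2 glues integrals over cones with a microlocal partition of unity. The cone integrals generalize the one-sided sums of [KS, W1]. The gluing is modelled on the Čech–de Rham collating formula [BT, §9].

For (II) we recover the variance of $f$ from its periods on Hecke translates of a single compact orbit. We choose moduli for which the units have small order. This device goes back to Prachar [P] and was used for nonvanishing problems by Rohrlich [Ro]. The use of power residues follows Veech's argument for tori [V].

The main new step is Proposition 8. It is a quantitative mixing statement of Michel–Venkatesh type (compare [BBK, BM]), on average over the modulus.

## 2. Proof of Theorem 2

### Cones

Write $\operatorname{Lie}H=\bigoplus_i\mathfrak h_i$ for the Lyapunov decomposition. There are $\chi_i\in\mathbb R^k$, possibly zero, with
$$\|\operatorname{Ad}(a)|_{\mathfrak h_i}\|\le C(1+|a|)^Ce^{\chi_i\cdot a}.$$
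Put $Z_i=\{x:\chi_i\cdot x\ge0\}$. Choose vectors $\theta_i$ close to $\chi_i$ such that any $k$ or fewer of them are linearly independent. For every set $J$ of indices,
$$\operatorname{cone}(\theta_j:j\in J)\subset\bigcup_{j\in J}Z_j.\tag{2.1}$$
Indeed, if $0$ lies in the convex hull of the $\chi_j$, the union is $\mathbb R^k$. Otherwise $(\sum c_j\chi_j)\cdot(\sum c_j\theta_j)>0$ for all convex weights $c_j$, provided the $\theta_j$ are close enough to the $\chi_j$. Then some $\chi_j$ is positive on $\sum c_j\theta_j$.

By (M), each $\omega\in\Omega^n$ and its derivatives decay exponentially in $\mathcal H^{-s_0}$. For a tuple $I=(i_0,\dots,i_p)$ with $p<k$, define
$$h_I\omega(x)=(-1)^{p+1}\int_{\mathbb R_+^{p+1}}\iota_{\theta_{i_p}}\cdots\iota_{\theta_{i_0}}\,\omega\Big(x+\sum_j r_j\theta_{i_j}\Big)\,dr,$$
and put $h_\emptyset=1$. These operators alternate in $I$ and produce equivariant $\mathcal H^{-s_0}$-valued forms. With graded commutators, Cartan's formula gives
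$$[d,h_I]=\sum_{j=0}^p(-1)^{p-j}h_{I\setminus i_j}.\tag{2.2}$$
For a tuple $I=(i_0,\dots,i_k)$ we have
$$\sum_{j=0}^k(-1)^jh_{I\setminus i_j}=\epsilon_I\Pi,\qquad\epsilon_I\in\{0,\pm1\}.\tag{2.3}$$
To see this, note that both sides vanish in degree below $k$. In degree $k$, the oriented cones over the faces of the simplex $(\theta_{i_0},\dots,\theta_{i_k})$ cover $\mathbb R^k$ with constant multiplicity, namely the winding number of its boundary about $0$.

### A microlocal partition of unity

Let $\Psi^m$ be the space of compactly supported convolution kernels of invariant pseudodifferential operators of order $m$ on the identity component of $H$. We use these standard facts.

- The $\Psi^m$ form a filtered algebra containing the enveloping algebra, and $\Psi^{-\infty}=C_c^\infty$.
- Each element has a conic microsupport in $(\operatorname{Lie}H)^*\setminus0$. The microsupport of a product lies in the intersection of the microsupports.
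- Conjugation moves microsupports by the coadjoint action.

This algebra acts through $\pi$ on smooth vectors and on distribution vectors.

The open cones $U_i=\{\xi:\xi|_{\mathfrak h_i}\ne0\}$ are $A$-invariant and cover $(\operatorname{Lie}H)^*\setminus0$. Choose $P_i^0\in\Psi^0$, microsupported in $U_i$, with $\sum P_i^0=1$. Choose $\psi\in C_c^\infty(\mathbb R^k)$ with $\int_A\psi(x-a)\,da=1$ for all $x$, and put
$$P_i(x)=\int_A\psi(x-a)\,aP_i^0a^{-1}\,da.$$
Then $\sum P_i=1$ and $P_i(x+a)=aP_i(x)a^{-1}$. On compact sets, $P_i$ and each of its derivatives form a bounded family in $\Psi^0$, uniformly microsupported in a closed subcone of $U_i$.

Let $Q$ belong to any such family, and let $x$ lie in a compact set. We claim that
$$\|Q\,\omega(x+b)\|_s\le C_se^{-\gamma|b|/2}\|\omega\|_{s+s_*}\qquad(b\in Z_i).\tag{2.4}$$

Put $L=1-\sum Y^2$, where $Y$ runs over a basis of $\mathfrak h_i$. Take the least $n$ with $2n>s+s_0+\dim H$. Since $L$ is elliptic on $U_i$, a microlocal parametrix gives $Q=Q'L^n+Q''$, with $Q'$ bounded in $\Psi^{-2n}$ and $Q''$ bounded in $\Psi^{-\infty}$. Both kernels are in $C_c^{s+s_0}$, so they map $\mathcal H^{-s_0}$ boundedly to $\mathcal H^s$. Thus
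$$\|Qw\|_s\le C_s(\|L^nw\|_{-s_0}+\|w\|_{-s_0}).$$
Write $x+b=x'+a$ with $a\in A$ and $x'$ in the fixed compact set. Then $\chi_i\cdot a\ge-C$, so $\operatorname{Ad}(a^{-1})$ is polynomially bounded on $\mathfrak h_i$. Now
$$L^n\omega(x+b)=\pi(a)(\operatorname{Ad}(a^{-1})L)^n\omega(x'),$$
and (M) gives (2.4).

### The homotopy

Put $Q_I=P_{i_0}\,dP_{i_1}\cdots dP_{i_p}$, and define
$$\mathsf K_p=\sum_{|I|=p+1}Q_Ih_I,\qquad E_p=\sum_{i_1,\dots,i_p}dP_{i_1}\cdots dP_{i_p}\,h_{(i_1,\dots,i_p)},\qquad E_0=1.$$
The coefficients of $Q_I$ and their derivatives are microsupported in every $U_{i_j}$. By (2.1), estimate (2.4) therefore applies at every point of the cone defining $h_I$. It also applies to the derivatives of $\omega$. So $\mathsf K_p\omega\in\Omega^{n-1}$, with the asserted tame estimate.

Since $\sum P_i=1$ and $\sum dP_i=0$,
$$\sum_{|I|=p+1}Q_I\sum_j(-1)^jh_{I\setminus i_j}=E_p\qquad(0\le p\le k).$$
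With (2.2) this gives $[d,\mathsf K_p]=E_{p+1}+E_p$ for $p<k$. With (2.3) it gives $E_k=\sum_I\epsilon_IQ_I\Pi$. Hence
$$\mathsf K=\sum_{p<k}(-1)^p\mathsf K_p,\qquad R=(-1)^k\sum_{|I|=k+1}\epsilon_IQ_I$$
satisfy the required identity. Finally, $\Pi d=0$ by Stokes' theorem. ∎

## 3. The adelic setting

Let $\mathbf G$ be simply connected, absolutely almost simple and anisotropic over $F$. Write $\mathfrak g$ for its Lie algebra, $\bar{\mathbf G}$ for its adjoint group, and $G_\infty=\mathbf G(F\otimes\mathbb R)$. The space $\mathcal X=\mathbf G(F)\backslash\mathbf G(\mathbb A)$ is compact. Give it the invariant probability measure, and let $\pi$ be the right regular representation. A function on $\mathcal X$ is *smooth* if it is smooth along $G_\infty$ and fixed by an open subgroup of $\mathbf G(\mathbb A_f)$.

Let $T$ be a maximal $F$-torus, with image $\bar T$ in $\bar{\mathbf G}$. Write $T(F\otimes\mathbb R)=A\times T_c$, where $A\cong\mathbb R^k$ is split, $k\ge1$, and $T_c$ is compact.

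**Theorem 3.** *Suppose $\mathbf G$ is not of type $G_2$, $F_4$ or $E_8$. Let $f$ be a smooth $T_c$-invariant function on $\mathcal X$. Suppose that for every $g\in\mathbf G(\mathbb A_f)$ the periodic function $a\mapsto f(ag)$ on $A$ has mean zero. Then*
$$\int_{\mathcal X} f=0\qquad\text{and}\qquad\int_A\langle\pi(a)f,f\rangle\,da=0.$$

The proof occupies §§3–5. Constants $c,C>0$ may change from line to line. They depend only on $\mathbf G$, $T$, $f$ and the fixed choices made below.

Write $x^g=g^{-1}xg$. The group $\bar T(F)$ acts unitarily on $L^2(\mathcal X)$ by $\pi(t)f(x)=f(x^t)$. On $T(F)$ this agrees with right translation.

### Discretization

Let $K$ be a compact open subgroup fixing $f$. Let $U\cong\mathbb Z^k$ be a torsion-free subgroup of finite index in $T(F)\cap K$. It embeds in $\bar T(F)$ and projects isomorphically onto a lattice in $A$. For a fundamental parallelepiped $D$ of this lattice, put
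$$\varphi=\int_D\pi(a)f\,da,\qquad\Phi(t)=\langle\pi(t)\varphi,\varphi\rangle.$$
For $g\in\mathbf G(\mathbb A_f)$ and $u\in U$ we have $\varphi(g^u)=\varphi(u_\infty g)$. The hypothesis therefore says:
$$u\mapsto\varphi(g^u)\text{ is periodic on }U\text{ and has mean zero.}\tag{3.1}$$
When $\int f=0$,
$$\Phi_0:=\sum_{u\in U}\Phi(u)=\operatorname{vol}(D)\int_A\langle\pi(a)f,f\rangle\,da\ \ge0.$$
We must show that $\int\varphi=0$ and $\Phi_0=0$.

### Heights

Fix a basis of $\mathfrak g$ and a large finite set $\Sigma$ of places containing the infinite ones. We require the following.

- Outside $\Sigma$, all the groups and the embedding $\operatorname{Ad}$ have good reduction.
- $K$ contains $K_v=\mathbf G(\mathcal O_v)$ as a direct factor for $v\notin\Sigma$.
- For $v\notin\Sigma$, the residue cardinality $q_v$ exceeds a large constant.
- $\bar T(\mathbb A)$ is the product of $\bar T(F)$, a compact subset of $\bar T(F_\Sigma)$, and $\prod_{v\notin\Sigma}\bar T(\mathcal O_v)$.

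The last condition can be met because $\bar T$ is anisotropic.

For $v\notin\Sigma$, let $\|g\|_v$ be the operator norm of $\operatorname{Ad}g$. Write $g\equiv g'$ *at $v$* if the images of $g$ and $g'$ lie in $\bar{\mathbf G}(\mathcal O_v)$ and have the same reduction. For $t\in\bar T(F)$, put
$$|t|_v=\max_{\alpha\text{ a root}}|\alpha(t)|_v\ge1,\qquad\operatorname{ht}(t)=\sum_v\log|t|_v.$$
Thus $|t|_v$ is the spectral radius of $\operatorname{Ad}t$.

By the product formula, a nonzero element of $F$ of logarithmic height $y$ is a unit at all but $O(1+y)$ places. In particular,
$$\text{distinct }t,t'\in\bar T(F)\text{ are congruent at }O(1+\operatorname{ht}t+\operatorname{ht}t')\text{ places.}\tag{3.2}$$
The function $\operatorname{ht}$ is a seminorm, and it is bounded below outside the finite torsion subgroup. By volume packing, a subgroup $\Lambda\subset\bar T(F)$ with $r$ generators satisfies
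$$\#\{t\in\Lambda:\operatorname{ht}t\le y\}\le C(1+Cy)^r.\tag{3.3}$$

### Spectral gap

We use property $(\tau)$ in its uniform form [C; EMMV, §4]: *there is $N$ such that $L^2_0(\mathcal X)^{\otimes N}$ is a tempered representation of $\mathbf G(F_v)$ for every $v$ at which this group is noncompact.*

For $v\notin\Sigma$ and $g\in\bar{\mathbf G}(F_v)$, let $e(g)$ be the orthogonal projection of $L^2_0(\mathcal X)$ onto the vectors fixed by $gK_vg^{-1}$. There is $\delta\in(0,1)$, independent of $v$, with
$$\|e(g)e(g')\|\le\|g^{-1}g'\|_v^{-\delta}.\tag{3.4}$$
To obtain this, take the part of the tensor power fixed by the centre and induce it to $\bar{\mathbf G}(F_v)$. Apply the bound of [CHH] and the uniform decay of the Harish-Chandra function. The image of $K_v$ has bounded index in $\bar{\mathbf G}(\mathcal O_v)$, so the resulting constant is uniform. It can be absorbed because $\|g^{-1}g'\|_v$ is either $1$ or at least $q_v$.

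Projections at different places commute, so the bounds (3.4) multiply.

For $v\in\Sigma$ and smooth mean-zero $f_1,f_2$, the same input gives
$$|\langle\pi(t)f_1,f_2\rangle|\le C|t|_v^{-c}\qquad(t\in\bar T(F)).\tag{3.5}$$
Here $C$ depends only on bounds for finitely many derivatives of the $f_i$ and on their level at $v$. Indeed, the image of $T(F_v)$ has finite index in $\bar T(F_v)$. Choose $g\in T(F_v)$ with $g^{-1}t$ in a fixed finite set. Then $\pi(g)^{-1}\pi(t)f_1$ has bounded Sobolev norms at $v$ (if $v$ is infinite) or bounded level at $v$ (if $v$ is finite). Now apply decay of matrix coefficients to $g$.

A geometric mean of (3.4) and (3.5) shows that, if $\int\varphi=0$,
$$|\Phi(t)|\le Ce^{-c\operatorname{ht}t}.\tag{3.6}$$

### Hecke averages

Call $v\notin\Sigma$ *split* if $T$ splits over $F_v$. By the assumption on the type, $\bar T$ then has a nonzero minuscule cocharacter. Let $\tau_v$ be its value at a uniformizer, and put $K_v'=\tau_vK_v\tau_v^{-1}$. This group has the same volume as $K_v$. Since the cocharacter is minuscule, $K'_v$ contains the first congruence subgroup $K_v(1)$. A subscript $S$ denotes the product over $v\in S$.

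For a finite set $S$ of split places, choose $\tau_S\in\bar T(F)$ that lies in $\tau_v\bar T(\mathcal O_v)$ for $v\in S$, in $\bar T(\mathcal O_v)$ for the other $v\notin\Sigma$, and in a fixed compact set at $\Sigma$. Put
$$\varphi_S=\pi(\tau_S)\varphi.$$
This function is fixed by $K'_S$, by $K_v$ for $v\notin S\cup\Sigma$, and by a compact open subgroup $J_\Sigma$ at the finite places of $\Sigma$. The subgroup $J_\Sigma$ and the bounds on the derivatives of $\varphi_S$ are independent of $S$. Since $\bar T$ is abelian, $\varphi_S$ satisfies (3.1), and $\langle\pi(t)\varphi_S,\varphi_S\rangle=\Phi(t)$.

Let $B_\varepsilon$ be the $\varepsilon$-ball about $1$ for a left-invariant metric on $G_\infty$, and put $d=\dim G_\infty$. There is $\varepsilon_0>0$ such that $(b,j)\mapsto xbj$ embeds $B_{\varepsilon_0}\times J$ in $\mathcal X$, for every $x$ and every compact subgroup $J\subset\mathbf G(\mathbb A_f)$.

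Indeed, suppose $\gamma\in\mathbf G(F)$ is conjugate into $B_{2\varepsilon_0}J$. The characteristic polynomial of $\operatorname{Ad}\gamma$ is integral and close to that of the identity, hence equal to it. By anisotropy $\gamma$ is central, and therefore trivial.

By packing, for open $J$ and small $\varepsilon$, the space $\mathcal X$ is covered by $C\varepsilon^{-d}/\operatorname{vol}J$ *cells* $xB_\varepsilon J$.

**Lemma 4** (compare [COU]). *Let $J$ be a compact open subgroup with direct factor $K'_S$. Let $\psi$ be a $J$-invariant function on $\mathcal X$. Suppose that $\|\psi\|_\infty$, the Lipschitz constant of $\psi$ along $G_\infty$, and $1/\operatorname{vol}J$ are all at most $Q\ge1$. Then for every $x$,*
$$\Big|\int_{K_S}\psi(xh)\,dh-\int_{\mathcal X}\psi\Big|\le CQ^Ce^{-c|S|}.$$

*Proof.* By (3.4), the difference has $L^2$ norm at most $2^{-|S|}Q$ as a function of $x$. It is $Q$-Lipschitz and is fixed by a group of volume $\operatorname{vol}J$. If its absolute value is $y$ somewhere, it is at least $y/2$ on a set of measure at least $c(y/Q)^d/Q$. Comparing the two bounds proves the lemma. ∎

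Conjugation by $U$ preserves $K_S$, so (3.1) gives $\int_{K_S}\varphi_S(h)\,dh=0$. Letting $|S|\to\infty$ in Lemma 4 gives $\int\varphi=0$. This is the first assertion of Theorem 3.

**Lemma 5.** *Let $v$ be split. Suppose that $g\in\bar{\mathbf G}(\mathcal O_v)$ with $g\not\equiv1$, or that $g\in\bar T(F_v)\setminus\bar T(\mathcal O_v)$. Then*
$$\int_{K_v}\|g^{h\tau_v}\|_v^{-\delta}\,dh\le\tfrac12.$$

*Proof.* In the second case the spectral radius, and hence the norm, is at least $q_v$. In the first case the norm is at least $q_v$ unless the reduction of $g$ fixes the point $h$ of the flag variety $K_v/(K_v\cap K_v')$. The adjoint group acts faithfully on this variety, so the fixed points form a proper subvariety of bounded degree. The integral is therefore at most $C/q_v+q_v^{-\delta}$. ∎

## 4. Mixing along Hecke translates of a compact orbit

Fix an integer $\kappa\ge\max(2,1/\delta)$. Let $\ell$ be a large integer, let $m\le e^\ell$ be a positive integer, and put
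$$\eta=\ell^\kappa,\qquad s_3=\ell^2\eta,\qquad s_2=\ell^4\eta,\qquad s_1=\ell^6\eta,\qquad s=\ell^8\eta.$$
A *pool* is a set $\mathcal P$ of at least $\ell^{12}\eta$ split places with $q_v-1\mid m$. Pools are constructed in §5. No constant below depends on $\ell$, $m$ or $\mathcal P$. For $v\in\mathcal P$ we have $\log q_v=O(\ell)$, and $u^m\in K_v(1)$ for all $u\in U$.

For $u\in U$, define
$$\mathcal C_S(u)=\int_{K_S}\varphi_S(h^u)\overline{\varphi_S(h)}\,dh,\qquad\mathcal C(u)=\mathbb E_S\,\mathcal C_S(u),$$
where $S$ is a uniformly random $s$-element subset of $\mathcal P$. These functions descend to $\mathcal U=U/U^m$, which has order at most $e^{k\ell}$. By (3.1),
$$\sum_{u\in\mathcal U}\mathcal C(u)=0.\tag{4.1}$$

We need one sampling bound. If $S'$ is a random $j$-element subset of a finite set $\mathcal Q\supset B$, and $x>0$, then Maclaurin's inequality gives
$$\mathbb E\,x^{|S'\cap B|}\le\exp\big((x-1)j|B|/|\mathcal Q|\big).\tag{4.2}$$

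The first lemma treats those $u$ that have a good rational approximation.

**Lemma 6.** *Let $t\in\bar T(F)$, and let $B$ be the set of $v\in S$ at which $t\not\equiv u$. Then*
$$\mathcal C_S(u)=I+O\big(\exp(C\operatorname{ht}t+C\ell|B|-cs)\big),$$
*where $|I|\le C\min(e^{-c\operatorname{ht}t},2^{-|B|})$. If $B=\emptyset$, then $I=\Phi(t)$.*

*Proof.* For $b\in K_B$ put
$$\psi_b(x)=\varphi_S(x^tb^u)\overline{\varphi_S(xb)}.$$
For $h\in K_{S\setminus B}$ we have $h^t\in h^uK_{S\setminus B}(1)$. Hence
$$\mathcal C_S(u)=\int_{K_B}\int_{K_{S\setminus B}}\psi_b(h)\,dh\,db.$$

The function $\psi_b$ is fixed by $K'_{S\setminus B}$. For $v\notin\Sigma$ we have $[K_v:K_v\cap gK_vg^{-1}]\le\|g\|_v^C$, and a similar bound holds, up to a constant factor, at the finite places of $\Sigma$. So Lemma 4 applies to $S\setminus B$ with $\log Q=O(1+\operatorname{ht}t+\ell|B|)$. It gives the stated formula with $I=\int_{K_B}\int_{\mathcal X}\psi_b\,db$. If $B=\emptyset$, this is $\Phi(t)$.

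At $v\notin\Sigma$, the two factors of $\psi_b$ are fixed by the conjugates of $K_v$ by $tu^{-1}b\tau_S$ and by $b\tau_S$. By (3.4),
$$\Big|\int_{\mathcal X}\psi_b\Big|\le C\prod_{v\notin\Sigma}\|(tu^{-1})^{b\tau_S}\|_v^{-\delta}.$$
Lemma 5 now gives $|I|\le C2^{-|B|}$. Each norm in the product is also at least the spectral radius $|t|_v$. A geometric mean with (3.5) gives $|I|\le Ce^{-c\operatorname{ht}t}$. ∎

The next lemma treats all other $u$.

**Lemma 7.** *There is $C_0$ such that, for large $\ell$, each $u\in U$ satisfies at least one of the following.*

- *$|\mathcal C(u)|\le Ce^{-c\eta}$.*
- *There is $t\in\bar T(F)$ with $\operatorname{ht}t\le C_0s/\ell$ and $t\equiv u$ at all but $C_0|\mathcal P|/\ell^2$ places of $\mathcal P$.*

*Proof.* Split $S$ at random as $S_0\sqcup S_1\sqcup S_2\sqcup S_3$, with $|S_i|=s_i$ for $i\ge1$. Write $h=h_0h_1h_2h_3$ accordingly. Fix $S_0,S_1,S_2$ and $h_0$. Then $S_3$ is a random subset of $\mathcal P'=\mathcal P\setminus(S_0\cup S_1\cup S_2)$. We show that either the remaining average is $O(e^{-c\eta})$ or $t$ exists.

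**Step 1: cells.** Put $\varepsilon=e^{-s_2}$ and
$$J=J_\Sigma\times K'_{S_0\cup S_1}\times K_{S_2}(1)\times\prod_{\text{other }v}K_v.$$
Cover $\mathcal X$ by $e^{O(\ell s_2)}$ cells. Partition $K_{S_1}$ into $N_0=e^{O(\ell s_2)}$ classes according to cells containing $h_0h_1$ and $(h_0h_1)^u$. On a class $E$ write
$$h_0h_1=\gamma xbj,\qquad(h_0h_1)^u=\gamma'x'b'j'.\tag{4.3}$$
Here $x,x'\in\mathbf G(\mathbb A)$ depend only on $E$. The elements $\gamma,\gamma'\in\mathbf G(F)$, $b,b'\in B_\varepsilon$ and $j,j'\in J$ depend measurably on $h_1$. Let $r=r(h_1)$ be the component of $j'(j^u)^{-1}$ in $K_{\mathcal P'}$. *None of these objects depends on $S_3$.*

Substitute $z=j_{S_3}h_3$. By the invariance and Lipschitz properties of $\varphi_S$,
$$\varphi_S(h)=\varphi_S(xh_2z)+O(\varepsilon),\qquad\varphi_S(h^u)=\varphi_S(x'h_2^u\,r\,z^u)+O(\varepsilon).$$

**Step 2: Cauchy–Schwarz.** The term $\varphi_S(xh_2z)$ does not involve $h_1\in E$. Apply Cauchy–Schwarz in $(h_2,z)$, and then rename $(h_2^u,z^u)$ as $(h_2,z)$. Up to $O(\varepsilon)$, the squared absolute value of the average over $E\times K_{S_2}\times K_{S_3}$ is at most
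$$C\,\mathbb E_{h_1,\tilde h_1\in E}\,\mathbb E_z\,\mathbb E_{h_2}\ \varphi_S(x'h_2rz)\overline{\varphi_S(x'h_2\tilde rz)}.$$
Tildes denote the objects attached to $\tilde h_1$.

By Lemma 4, the average over $h_2$ equals
$$\langle\pi(rz)\varphi_S,\pi(\tilde rz)\varphi_S\rangle+O(e^{C\ell s_3-cs_2}).$$
Let $\mathcal D(h_1,\tilde h_1)$ be the set of $v\in\mathcal P'$ at which $r\not\equiv\tilde r$. By (3.4) and Lemma 5, the absolute value of the inner product has $z$-average at most $C2^{-|\mathcal D\cap S_3|}$.

Call the pair $(h_1,\tilde h_1)$ *resonant* if $|\mathcal D|<|\mathcal P|/\ell^2$. For any other pair, (4.2) gives
$$\mathbb E_{S_3}2^{-|\mathcal D\cap S_3|}\le e^{-\eta/2}.$$

Discard the classes of measure below $e^{-\eta}/N_0$. If the proportion of resonant pairs is at most $e^{-\eta}$ in each remaining class, the required bound follows. Otherwise there are an element $h_1$ and a set $Y\subset K_{S_1}$ of measure at least $e^{-C\ell s_2}$, all of whose elements lie in the class of $h_1$ and are resonant with $h_1$. We construct $t$ from $Y$.

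**Step 3: a spanning set.** For $\tilde h_1\in Y$, put $\sigma=\gamma\tilde\gamma^{-1}$ and $\sigma'=\gamma'\tilde\gamma'^{-1}$. These lie in $\mathbf G(F)$. By (4.3),
$$\sigma h_0\tilde h_1=h_0h_1\,b^{-1}\tilde b\,j^{-1}\tilde j,\qquad\sigma'(h_0\tilde h_1)^u=(h_0h_1)^u\,b'^{-1}\tilde b'\,j'^{-1}\tilde j'.\tag{4.4}$$
At the places of $\mathcal P'$ these equations read $\sigma=j^{-1}\tilde j$ and $\sigma'=j'^{-1}\tilde j'$. Thus
$$\sigma'\equiv\sigma^u\quad\text{at every }v\in\mathcal P'\setminus\mathcal D(h_1,\tilde h_1).\tag{4.5}$$

We claim that the matrices $\operatorname{Ad}\sigma$ span $\operatorname{End}_F\mathfrak g$. Suppose a nonzero functional kills them all. Composing it with $\operatorname{Ad}$ at one infinite place gives a real-analytic function on $G_\infty$. This function is nonzero, by Burnside's theorem, and it lies in a fixed finite-dimensional space. Let $Z$ be its zero set in $B_{\varepsilon_0/2}$. The uniform sublevel estimate for such spaces [KM, Prop. 3.4] gives $\operatorname{vol}(ZB_y)\le Cy^c$.

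By (4.4), $h_0Y\subset h_0h_1ZJ$ in $\mathcal X$. Take a $J$-invariant, $1/y$-Lipschitz cutoff that equals $1$ on $h_0h_1ZJ$ and vanishes outside $h_0h_1ZB_yJ$. Lemma 4, applied to $S_1$ at the point $h_0$, gives
$$\operatorname{meas}Y\le Cy^c+C(e^{\ell s_2}/y)^Ce^{-cs_1}.$$
Taking $y=e^{-c's_1}$ with $c'$ small, we get $\operatorname{meas}Y\le Ce^{-cs_1}$. This contradicts the lower bound for $Y$, since $s_1=\ell^2s_2$. The claim follows.

**Step 4: the rational point.** Choose $n=(\dim\mathfrak g)^2$ elements of $Y$ for which the $\operatorname{Ad}\sigma_i$ form a basis. Let $\Delta\in F^\times$ be the determinant of this basis. Define an endomorphism $\Theta$ of $\operatorname{End}_F\mathfrak g$ by
$$\Theta(\operatorname{Ad}\sigma_i)=\operatorname{Ad}\sigma_i'.$$
By (4.4), $\Delta$ and the entries of $\Theta$ have logarithmic height $O(\ell s)$.

Let $\rho$ be the representation of $\bar T$ on $\operatorname{End}\mathfrak g$ given by $\rho(t)\xi=(\operatorname{Ad}t)^{-1}\xi\operatorname{Ad}t$. By (4.5), $\Theta\equiv\rho(u)$ at every place of $\mathcal P'$ outside the $n$ sets $\mathcal D$ and the $O(\ell s)$ places where $\Delta$ is not a unit. So this congruence fails at only $O(|\mathcal P|/\ell^2)$ places of $\mathcal P$.

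The representation $\rho$ is faithful and has determinant one, so its image is closed in the space of matrices. Evaluate a fixed set of defining polynomials of the image at $\Theta$. The values have height $O(\ell s)$ and vanish modulo at least $|\mathcal P|/2$ places. Hence they are zero.

Thus $\Theta=\rho(t)$ for some $t\in\bar T(F)$. The roots occur among the weights of $\rho$, so $t\equiv u$ wherever $\Theta\equiv\rho(u)$.

**Step 5: its height.** For $v\in S_0$, give $\operatorname{End}(\mathfrak g\otimes F_v)$ the operator norm of the lattice $\operatorname{Ad}(h_{0,v}\tau_v)\mathfrak g(\mathcal O_v)$. Use the standard norm elsewhere. Conjugation has determinant one, so this change does not affect $|\Delta|_v$.

By (4.4), at a finite place the matrices $\operatorname{Ad}\sigma_i$ and $\operatorname{Ad}(u\sigma_i'u^{-1})$ have norm at most $R_v$, where
$$R_v=q_v^C\ \ (v\in S_1),\qquad R_v=C\ \ (v\in\Sigma),\qquad R_v=1\ \ \text{otherwise}.$$
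The map $\rho(tu^{-1})$ sends the first family to the second. Its spectral radius is at least $|t|_v$, because $u$ lies in a compact subgroup of $T(F_v)$. Cramer's rule therefore gives
$$|t|_v\le C_vR_v^n/|\Delta|_v,$$
with $C_v=1$ outside $\Sigma$. At the infinite places $\sigma_i$ and $\sigma_i'$ are bounded, and the same inequality follows by using $\rho(t)$. The product formula now gives $\operatorname{ht}t=O(\ell s_1)=O(s/\ell)$. ∎

**Proposition 8.** *Let $u\in U$, and let $\ell$ be large.*

1. *If $\operatorname{ht}t\le\eta$ and $t\equiv u$ at all places of $\mathcal P$, then $\mathcal C(u)=\Phi(t)+O(e^{-c\eta})$.*
2. *If no $t\in\bar T(F)$ with $\operatorname{ht}t\le\eta$ is congruent to $u$ at all but at most $|\mathcal P|/\ell^2$ places of $\mathcal P$, then $\mathcal C(u)=O(e^{-c\eta})$.*

*Proof.* The first statement follows from Lemma 6.

For the second, we may assume that Lemma 7 provides an element $t$. Let $B_t\subset\mathcal P$ be the set where $t\not\equiv u$. By (4.2) with $x=2$, we have $|B_t\cap S|\le s\ell^{-3/2}$ except with probability $O(e^{-\eta})$. When this inequality holds, the error in Lemma 6 is $O(e^{-cs})$.

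By hypothesis, either $\operatorname{ht}t>\eta$ or $|B_t|>|\mathcal P|/\ell^2$. In the first case $|I|\le Ce^{-c\eta}$. In the second, (4.2) with $x=1/2$ gives $\mathbb E_S|I|\le Ce^{-c\eta}$. ∎

## 5. Proof of Theorem 3

Suppose that $\Phi_0>0$. We construct a subgroup $\Lambda\subset\bar T(F)$ for which the upper and lower bounds on $\sum_{t\in\Lambda}\Phi(t)$ are incompatible.

### Choice of the pool

Let $\Lambda_\Sigma\subset\bar T(F)$ be the finitely generated group of elements integral outside $\Sigma$. By (3.3) and (3.6), there is a finite set $W\subset\Lambda_\Sigma\setminus U$ with
$$\sum_{t\in\Lambda_\Sigma\setminus(U\cup W)}|\Phi(t)|\le\Phi_0/2.\tag{5.1}$$
We first find places that separate $W$ from $U$.

Let $E/\mathbb Q$ be a finite Galois extension that contains $F$ and $\sqrt{-1}$ and splits $T$. The simple roots embed $\Lambda_\Sigma$ in a finite product $\mathcal G$ of copies of the group of $\Sigma$-units of $E$. Since $\mathcal G/U$ is finitely generated, there is $n$ with $W\cap U\mathcal G^n=\emptyset$.

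Take $t\in W$ and a representative $u_0$ of a class in $U/U^n$. For some root $\alpha$, the number $\alpha(tu_0^{-1})$ is not an $n$th power in $E$. Since $\sqrt{-1}\in E$, the Grunwald–Wang theorem shows that it fails to be an $n$th power in infinitely many completions. So some Galois automorphism over $E$ fixes none of its $n$th roots.

Pass to a Galois closure over $\mathbb Q$, and consider the Chebotarev set of rational primes defined by this automorphism. Almost every prime in this set splits completely in $E$, and has a divisor $\mathfrak p$ modulo which $\alpha(tu_0^{-1})$ is not an $n$th power. The place $v$ of $F$ below $\mathfrak p$ is split and has degree one, and
$$t\not\equiv u\text{ at }v\qquad\text{for all }u\in u_0U^n.\tag{5.2}$$
This gives finitely many Chebotarev sets. If $W$ is empty, use the primes that split completely in $E$.

Each of these sets contains many primes for which the numbers $p-1$ have a small common multiple. Fix an integer $j$ and let $x$ be large. Let $\mathcal A$ be the set of products of $j$ distinct primes that are at most $\log x$ and do not divide the relevant discriminants. Then $|\mathcal A|\ge(\log x)^{j-1}$, and the elements of $\mathcal A$ have a common multiple $D_x\le x^2$.

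We use the Siegel–Walfisz theorem for Chebotarev sets, which is contained in [MM]. It says that the primes up to $y$ in a Chebotarev set are equidistributed among the reduced classes modulo $a$, uniformly for $a\le(\log y)^j$ coprime to the discriminant. Hence, for each $a\in\mathcal A$, there are at least $cx/\log x$ integers $b\le x$ such that $ab+1$ is a prime in the given set. By pigeonholing, one value of $b$ works for at least $c(\log x)^{j-2}$ values of $a$.

Let $m$ be $D_x$ times the product of these values $b$, one for each Chebotarev set. Then $m\le e^\ell$ for an integer $\ell\asymp\log x$. Take $j=\kappa+15$. For each Chebotarev set, choose exactly $2\ell^{12}\eta$ of the resulting places. Call this collection a *block*, and let $\mathcal P_0$ be the union of the blocks.

### Making approximate congruences exact

We select pairs $(u,t)\in\mathcal U\times\bar T(F)$ with $\operatorname{ht}t\le\eta$. Start with the $k$ pairs $(u,u)$, where $u$ runs through a basis of $U$. At each stage, let $\mathcal P$ be the set of places in $\mathcal P_0$ at which $t\equiv u$ for every selected pair.

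Select a further pair if it has $\operatorname{ht}t\le\eta$, lies outside the group generated by the earlier pairs, and satisfies $t\equiv u$ at all but at most $|\mathcal P|/\ell^2$ places of $\mathcal P$.

Fewer than $2k\ell$ pairs can be selected. Otherwise, the first $2k\ell$ pairs have $2^{2k\ell}>|\mathcal U|$ distinct subset products. Two of these have the same first coordinate. Their quotient is a pair $(1,t)$ with $t\ne1$ and $\operatorname{ht}t\le2k\ell\eta$. It satisfies $t\equiv1$ at $(1-2k/\ell)|\mathcal P_0|$ or more places. This contradicts (3.2).

When the process stops, $\mathcal P$ omits at most a fraction $2k/\ell$ of $\mathcal P_0$. So, for large $\ell$, it is a pool and it meets every block.

Let $\mathcal S$ be the group generated by the selected pairs, and let $\Lambda$ be its projection to $\bar T(F)$. Every $(u,t)\in\mathcal S$ satisfies $t\equiv u$ on all of $\mathcal P$. By construction and (5.2),
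$$U\subset\Lambda,\qquad\Lambda\cap W=\emptyset.\tag{5.3}$$

### Upper bound

Apply §4 to $\mathcal P$. By the stopping rule, each $u\in\mathcal U$ either satisfies the hypothesis of Proposition 8(2), or occurs in a pair $(u,t)\in\mathcal S$ with $\operatorname{ht}t\le\eta$. In the latter case $t$ is unique by (3.2), and Proposition 8(1) applies.

Let $\nu\ge1$ be the order of the kernel of $\mathcal S\to\Lambda$. Then (4.1) becomes
$$0=\nu\sum_{t\in\Lambda,\ \operatorname{ht}t\le\eta}\Phi(t)+O(e^{k\ell-c\eta}).$$
The group $\Lambda$ has fewer than $2k\ell$ generators, and $\eta\ge\ell^2$. By (3.3) and (3.6), the sum of $|\Phi(t)|$ over $t\in\Lambda$ with $\operatorname{ht}t>\eta$ is $O(e^{-c\eta})$. Therefore
$$\Big|\sum_{t\in\Lambda}\Phi(t)\Big|\le Ce^{-c\eta}.\tag{5.4}$$

### Lower bound

For $v\notin\Sigma$, let $\lambda$ range over $\bar T(F_v)/\bar T(\mathcal O_v)$, and put
$$\epsilon_v=\sum_{\lambda\ne1}\|\lambda\|_v^{-\delta}\le Cq_v^{-\delta}\le\tfrac12.$$
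Suppose that each of finitely many vectors $w_\lambda\in L_0^2(\mathcal X)$ is fixed by $\lambda K_v\lambda^{-1}$. Then (3.4) and the Schur test give
$$\Big\|\sum_\lambda w_\lambda\Big\|^2\ge(1-\epsilon_v)\sum_\lambda\|w_\lambda\|^2.\tag{5.5}$$

Let $V$ be the set of places outside $\Sigma$ at which some selected generator of $\Lambda$ is not integral. Then $|V|=O(\ell\eta)$. Put $\Lambda_0=\Lambda\cap\Lambda_\Sigma$. For a finite set $Y\subset\Lambda$, apply (5.5) successively at the places of $V$. This gives
$$\Big\|\sum_{t\in Y}\pi(t)\varphi\Big\|^2\ge\prod_{v\in V}(1-\epsilon_v)\sum_{Z\in\Lambda/\Lambda_0}\Big\|\sum_{t\in Y\cap Z}\pi(t)\varphi\Big\|^2.$$
Divide by $|Y|$ and let $Y$ run through a Følner sequence. Since $\Phi$ is absolutely summable on $\Lambda$,
$$\sum_{t\in\Lambda}\Phi(t)\ge\prod_{v\in V}(1-\epsilon_v)\sum_{t\in\Lambda_0}\Phi(t).$$

The last sum is at least $\Phi_0/2$, by (5.1) and (5.3). At most $[F:\mathbb Q]$ places have a given norm, so $\sum_{v\in V}q_v^{-\delta}\le C|V|^{1-\delta}$. Hence
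$$\sum_{t\in\Lambda}\Phi(t)\ge\tfrac12\Phi_0\exp\big(-C(\ell\eta)^{1-\delta}\big).$$
The choice of $\kappa$ gives $(\ell\eta)^{1-\delta}=o(\eta)$. For large $\ell$ this contradicts (5.4). Thus $\Phi_0=0$. ∎

## 6. Proof of Theorem 1

Apply Theorem 2 to $L_0^2(\Gamma\backslash G)$ and average the primitives over $M$. This proves (a).

The Hermitian form $\int_A\langle\pi(a)f,g\rangle\,da$ on smooth mean-zero functions is positive semidefinite. By Cauchy–Schwarz, condition (2) gives $\int_A\pi(a)f\,da=0$ as a distribution. So Theorem 2 also proves (2)$\Rightarrow$(3). The implication (3)$\Rightarrow$(1) is Stokes' theorem.

Assume (1). By strong approximation and the congruence hypothesis, $f$ lifts to a smooth function on $\mathcal X$. By approximating a regular element of a maximally split Cartan subalgebra, we find a maximal $F$-torus $T$ containing a maximal split torus of $G_\infty$. After conjugating, we may identify its split part with $A$. Then $T_c$ maps into $M$.

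Since $T$ is anisotropic, every $g\in\mathbf G(\mathbb A_f)$ gives a compact $A$-orbit in $X$. Theorem 3 now yields (2), unless $\mathbf G$ has type $G_2$, $F_4$ or $E_8$.

For these three types we choose $T$ inside an $F$-subgroup $\mathbf H$ of type $A_2$, $D_4$ or $D_8$ respectively.

- For $G_2$ and $F_4$, take the subgroup defined by the long roots of $T$.
- For $E_8$, let $\mathbf H_0$ be the involution centralizer of type $D_8$ in the split group. The three real forms of $E_8$ contain the symmetric subalgebras $\mathfrak{so}(8,8)$, $\mathfrak{so}(12,4)$ and $\mathfrak{so}(16)$, which have the full real ranks $8$, $4$ and $0$. These pairs define classes in $H^1(F_v,\mathbf H_0)$ at the real places. The classes come from a single class in $H^1(F,\mathbf H_0)$ [PR, Prop. 6.17]. By the Hasse principle [PR, Thm. 6.6], twisting the split group by this class gives $\mathbf G$. Let $\mathbf H$ be the twist of $\mathbf H_0$, and choose $T$ in $\mathbf H$ as above.

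Let $\iota:\tilde{\mathbf H}\to\mathbf H\subset\mathbf G$ be the simply connected cover. For $g\in\mathbf G(\mathbb A_f)$, the function $f_g(y)=f(\iota(y)g)$ on $\tilde{\mathbf H}(F)\backslash\tilde{\mathbf H}(\mathbb A)$ satisfies the hypotheses of Theorem 3. Hence
$$\int f_g=0,\qquad\int_A\langle\pi(a)f_g,f_g\rangle\,da=0.\tag{6.1}$$
The derivatives of $f_g$ are bounded independently of $g$. Property $(\tau)$ for $\tilde{\mathbf H}$ therefore gives $|\langle\pi(a)f_g,f_g\rangle|\le Ce^{-c|a|}$, uniformly in $g$.

Fix $v\notin\Sigma$ and a sequence $g_j\to\infty$ in $\mathbf G(F_v)$. For smooth $K$-invariant $\psi$, the functions $x\mapsto\int_{K_v}\psi(xhg_j)\,dh$ converge to $\int\psi$ in $L^2$ by (3.4), which holds in all types. They are equicontinuous on $\mathcal X/K$, so they converge uniformly.

Average (6.1) over $g\in K_vg_j$, and apply this convergence to $\psi=f$ and to $\psi=(\pi(a)f)\bar f$. Dominated convergence in $a$ gives (2).

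Finally, every invariant distribution annihilates the functions in (3), and hence those in (1). The density statement follows from the Hahn–Banach theorem. ∎
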